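\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\title{Semipositivity and the cone theorem in mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\NE}{\overline{NE}}
\newcommand{\cO}{\mathcal O}
\newcommand{\bB}{\mathbf B}
\newcommand{\bH}{\mathbf H}
\newcommand{\KK}{\mathbb K}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fp}{\mathfrak p}
\newcommand{\uA}{\underline A}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
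\newtheorem{rem}[thm]{Remark}
\newtheorem{say}[thm]{}
\newtheorem{step}{Step}

\begin{document}

\begin{abstract}
We prove a semipositivity theorem for adjoint divisors on semi-log-canonical pairs of arbitrary dimension in mixed characteristic. It needs no resolution of singularities and allows every residue characteristic. We deduce the cone theorem for such pairs: the negative extremal rays are locally finite, and each is spanned by a curve. The rationality theorem follows.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec1}

This paper establishes the cone theorem for arithmetic schemes of arbitrary dimension, with the singularities that occur in the moduli theory of stable varieties. We fix a Dedekind domain $\Lambda$ of characteristic zero whose residue fields at maximal ideals are perfect of positive characteristic. Examples are $\mathbb Z$, $\mathbb Z_p$, and the ring of Witt vectors of a perfect field.

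\begin{thm}[Cone theorem]\label{thm-cone}
Let $(X,\Delta)$ be a semi-log-canonical pair, flat and of finite type over $\Lambda$, whose generic fiber has dimension $n-1$. Let $f:X\to T$ be a projective morphism to a $\Lambda$-scheme of finite type. Then there are countably many curves $C_i$ in geometric fibers of $f$, and points $z_i\in C_i$, with the following properties.
\begin{itemize}
\item[(1)] $\NE(X/T)=\NE(X/T)_{K_X+\Delta\geq 0}+\sum_i\mathbb R_{\geq 0}[C_i]$.
\item[(2)] For every $f$-ample $\mathbb R$-divisor $A$, only finitely many $C_i$ satisfy $(K_X+\Delta+A)\cdot C_i<0$.
\item[(3)] $0<-(K_X+\Delta)\cdot C_i<2n\mult_{z_i}C_i$ for every $i$.
\end{itemize}
\end{thm}

The cone theorems for singular pairs in mixed characteristic that we know from the literature are confined to dimension at most four, and are conditional in dimension four (see \ref{say-comments}). We derive Theorem \ref{thm-cone} from the following statement.

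\begin{thm}[Semipositivity theorem]\label{thm-semi}
Let $f:(X,\Delta)\to T$ be as in Theorem \ref{thm-cone}. Let $L$ be an $f$-ample $\mathbb R$-divisor such that
$$
L\cdot C\geq 2n\mult_zC
$$
for every curve $C$ in a geometric fiber of $f$ and every closed point $z\in C$. Then $K_X+\Delta+L$ is $f$-nef, and in fact $f$-ample.
\end{thm}

It is essential for Theorem \ref{thm-cone} that $L$ need not be Cartier. In the next three corollaries, $f:(X,\Delta)\to T$ is again as in Theorem \ref{thm-cone}.

\begin{cor}[Rationality theorem]\label{cor-rat}
Assume that $K_X+\Delta$ is not $f$-nef, and let $H$ be an $f$-ample Cartier divisor. Then
$\sup\{t\mid H+t(K_X+\Delta)\text{ is $f$-nef}\}$
is a rational number.
\end{cor}

\begin{cor}\label{cor-strict}
Let $N$ be an $\mathbb R$-Cartier divisor such that $N-(K_X+\Delta)$ is $f$-ample. If $N$ has positive degree on every curve in a geometric fiber of $f$, then $N$ is $f$-ample. Moreover, if $-(K_X+\Delta)$ is $f$-ample, then $\NE(X/T)$ is spanned by finitely many curves.
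\end{cor}

\begin{cor}\label{cor-fib}
Let $g:X\to Y$ be a $T$-morphism to a projective $T$-scheme, and let $H_Y$ be very ample on $Y$ over $T$. If $K_X+\Delta$ is $g$-nef, then $K_X+\Delta+2n\,g^*H_Y$ is $f$-nef.
\end{cor}

The core of the paper is a pointwise form of Theorem \ref{thm-semi}. Let $V$ be a complete discrete valuation ring of characteristic zero with algebraically closed residue field of characteristic $p>0$. Let $\varpi$ be a uniformizer and let $\KK$ be the fraction field.

\begin{thm}[Basic semipositivity theorem]\label{thm-basic}
Let $X$ be a normal integral scheme of dimension $n\geq 2$, flat and projective over $V$. Let $\Delta$ be an effective $\mathbb Q$-divisor such that $K_X+\Delta$ is $\mathbb Q$-Cartier, let $L$ be an ample $\mathbb Q$-divisor, and put $D=K_X+\Delta+L$. Let $z\in X$ be a closed point with the following properties.
\begin{itemize}
\item[(i)] Over some open neighborhood of $z$, every divisor with center in the special fiber has non-negative log discrepancy for $(X,\Delta)$.
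\item[(ii)] $L-(n+1)E$ is ample on the blow-up of $z$, where $E$ is the exceptional Cartier divisor.
\item[(iii)] The base ideal at $z$ of some Cartier multiple of $D$ contains a power of $\varpi$.
\end{itemize}
Then $D\cdot C\geq 0$ for every curve $C$ through $z$ in the special fiber.
\end{thm}

\begin{say}[Comments]\label{say-comments}
Over $\mathbb C$, Fujino \cite{F2} proved semipositivity theorems for semi-log-canonical families. By Koll\'ar's criterion \cite{Ko}, they give the projectivity of moduli spaces of stable varieties. They also show that $K_X+\Delta+2F$ is nef for a stable family over a curve with fiber $F$. Corollary \ref{cor-fib} is an arithmetic counterpart of this last statement. The cone theorem for complex log canonical pairs is due to Ambro \cite{A} and Fujino \cite{F1}. Like \cite{F2}, it rests on mixed Hodge theory and on resolution of singularities. Neither tool is available over $\mathbb Z$, and Mori's deformation argument \cite{Mo} does not apply to curves in the singular locus.

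In mixed characteristic, Tanaka \cite{Ta} treated surfaces. The minimal model program for threefolds was developed in \cite{BMP} and \cite{TY}. In particular, \cite{BMP} proves the cone theorem for $\mathbb Q$-factorial dlt threefolds away from residue characteristics $2$, $3$, and $5$. Waldron \cite{W} recently proved it for $\mathbb Q$-factorial log canonical fourfolds. He excludes the same characteristics, and assumes that log resolutions exist and that $K_X+\Delta$ is numerically equivalent to an effective divisor. In arbitrary dimension, the closest results are those of Cascini, Tanaka, and Xu \cite{CTX}. They proved the rationality theorem and the ampleness of strictly nef adjoint divisors for strongly $F$-regular pairs over an algebraically closed field of characteristic $p$.
\end{say}

Our substitute for Hodge theory is Bhatt's vanishing theorem (see \cite{Bh} and \cite{BMP}). It only produces sections lying in a test ideal, and this ideal can be nontrivial even for a klt pair. So one loses something each time $K_X$ is added. The main new point, Theorem \ref{thm-val}, says that on a log canonical pair nothing is lost {\em along a given real valuation}. We have no control over the valuation to which it will be applied, so it is not enough to treat divisorial ones.

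\begin{rem}\label{rem-credit}
(1) We do not prove that the curves $C_i$ can be chosen rational, or that the rays can be contracted. We also do not remove the multiplicity from Theorem \ref{thm-cone} (3). In these respects the low-dimensional results quoted above say more.

(2) Stable sections and their lifting from divisors come from \cite{BMP} and \cite{TY}. The use of Skoda complexes in this setting comes from \cite{HLS}, and that of Seshadri constants for adjoint systems from \cite{De}. Adding one copy of $K_X$ at a time goes back to Siu \cite{Si}. Feeding the base ideal of an adjoint divisor back into a vanishing theorem is familiar from \cite{PS}.

(3) Log discrepancies of arbitrary valuations were studied by Jonsson and Musta\c t\u a \cite{JM} in characteristic zero, and by Canton \cite{Ca} in characteristic $p$. Our invariant $w_v$ is a mixed characteristic analogue of Canton's. Related invariants defined by differentials appear in \cite{Te} and \cite{Mae}. The proof of Theorem \ref{thm-val} uses MacLane's key polynomials \cite{Mac}.
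\end{rem}

The paper is organized as follows. Section \ref{sec2} fixes notation and contains elementary lemmas on valuations and Seshadri constants. Section \ref{sec3} reviews stable forms and adapts their properties to our needs. The theorems are proved in Section \ref{sec4}, and the corollaries in Section \ref{sec5}. Boundaries always have rational coefficients, and curves are integral.

\section{Preliminaries}\label{sec2}

\begin{say}[Pairs and cones]
A normal pair is log canonical if every divisor on every normal birational model has non-negative log discrepancy. Semi-log-canonical pairs are defined as in \cite[Definition 2.6]{F2}. We use only that $K_X+\Delta$ is $\mathbb Q$-Cartier and pulls back to a log canonical pair, with effective boundary, on the normalization.

The space $N^1(X/T)_{\mathbb R}$ is finite dimensional and Kleiman's criterion holds (see \cite[Chapter IV]{Kl} and \cite{Ke}). Nefness can be tested over the closed points of $T$. A curve in a geometric fiber defines a class in $\NE(X/T)$ that has integral degree on each Cartier divisor.
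\end{say}

\begin{say}[Models and forms]
Let $F$ be a finitely generated extension of $\KK$ of transcendence degree $n-1$, with an algebraic closure $\overline F$. A {\em model} of $F$ is a normal integral projective $V$-scheme $X$ with function field $F$. It has dimension $n$. Let $\omega_X^\bullet$ be its dualizing complex over $V$, with lowest cohomology sheaf $\omega_X$ in degree zero. The generic stalk of $\omega_X$ is $\omega_F=\Omega^{n-1}_{F/\KK}$. Thus a nonzero $\eta\in\omega_F$ defines a canonical divisor $\dv\eta$ on each model. For a finite extension $F'/F$, the trace map of duality theory is $g\eta\mapsto\Tr_{F'/F}(g)\eta$ at the generic point.
\end{say}

\begin{say}[b-divisors]\label{say-b}
By a {\em b-divisor} we mean a $\mathbb Q$-Cartier $\mathbb Q$-divisor on a model of a finite extension of $F$ in $\overline F$, identified with all its pull-backs. Every b-divisor is Cartier on some such model, as one sees by extracting roots of local equations. Bigness always refers to the generic fiber. If $M$ lives on a model of $F$ dominating $X$, then $M_X$ is its push-forward to $X$.

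Let $R=\cO_{X,z}$. A relation between b-divisors, or a property of one, holds {\em over $R$} if it holds on $Y\times_X\Spec R$ for a sufficiently high model $Y\to X$.

A nonzero finitely generated $V$-submodule $W\subset\overline F$ defines a semiample b-divisor $M_W$ by $\cO(M_W)=W\cdot\cO$. For a finite set $\Phi\subset\overline F$, we put $P_\Phi=M_W$, where $W$ is spanned by $1$ and $\Phi$. Thus
$$
P_\Phi=\max\{0,-\dv g\mid g\in\Phi\}.
$$
We write $P_g$ for $P_{\{g\}}$. A sum of divisors of the form $P_\Phi$ is again of this form, by taking products of elements. If $\Phi$ contains a transcendence basis, then $P_\Phi$ is big. If $g$ is a root of a monic polynomial with coefficients in $\Phi$, then $P_g\leq P_\Phi$.
\end{say}

\begin{say}[Valuations]
A {\em valuation} of $F$ means a real valuation $v$ that is non-negative on $V$ and has $v(\varpi)=1$. Its valuation ring is $\cO_v$. The {\em Gauss extension} of $v$ to $F(y)$ with value $\rho\in\mathbb R$ is $\sum c_iy^i\mapsto\min_i(v(c_i)+i\rho)$. For an extension $v'$ of $v$ to a finite extension $F'$, we pass to completions and set
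$$
\delta(v'/v)=\inf_{0\neq h\in\widehat{F'}}\bigl(v(\Tr_{\widehat{F'}/\widehat F}h)-v'(h)\bigr)\in[0,\infty).
$$

A valuation $u$ is {\em divisorial} if $u=\ord_\Gamma/\ord_\Gamma\varpi$ for a component $\Gamma$ of the special fiber of a model. Equivalently, its residue field has transcendence degree $n-1$ over that of $V$. In this case we put
$$
A_u(\eta)=(1+\ord_\Gamma\eta)/\ord_\Gamma\varpi.
$$
If $K_X=\dv\eta$, then $A_u(\eta)-u(K_X+\Delta)$ is a positive multiple of the log discrepancy of $\Gamma$ for $(X,\Delta)$.
\end{say}

\begin{lem}\label{lem-div}
Let $u$ be a divisorial valuation of $F$.
\begin{itemize}
\item[(1)] An extension $u'$ to a finite extension is divisorial, and $A_{u'}(\eta)=A_u(\eta)+\delta(u'/u)$.
\item[(2)] A Gauss extension $\widetilde u$ with rational value is divisorial, and $A_{\widetilde u}(\eta\wedge dy/y)=A_u(\eta)$.
\end{itemize}
\end{lem}

\begin{proof}
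Divisoriality is clear from the residue fields. In (1), let $e$ be the ramification index and $d$ the exponent of the different. Then $\ord_{\Gamma'}\eta=e\ord_\Gamma\eta+d$. The local trace maps the $j$-th power of the maximal ideal onto the $\lfloor(j+d)/e\rfloor$-th power (see \cite[Chapter III, Proposition 7]{Se}). Hence $\delta(u'/u)=(d-e+1)/\ord_{\Gamma'}\varpi$, which gives (1).

In (2), let $\pi$ be a uniformizer of $\cO_u$ and let $\eta_0$ generate the canonical module of $\cO_u$. The valuation $\widetilde u$ is obtained by blowing up strata of the normal crossing divisor $\{\pi=0\}+\{y=0\}+\{y=\infty\}$ on $\mathbb P^1_{\cO_u}$. So $\eta_0\wedge dy/(\pi y)$ has a simple pole along it. This proves the formula for $\eta=\eta_0/\pi$, and hence for all $\eta$.
\end{proof}

\begin{defn}\label{def-A}
We give the set of valuations of $F$ the topology generated by the sets $\{v\mid v(g)\in I\}$, where $g\in F^\times$ and $I$ is an open interval {\em or} $I=\{0\}$. We put
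$$
\uA_v(\eta)=\sup_{\mathcal U}\ \inf\{A_u(\eta)\mid u\in\mathcal U\text{ divisorial}\}\in[-\infty,\infty],
$$
where $\mathcal U$ runs over the neighborhoods of $v$. This function is lower semicontinuous in $v$. Because we allow $I=\{0\}$, having center in a given open subset of a model is an open condition.
\end{defn}

\begin{lem}\label{lem-A}
Let $v$ be a valuation of $F$.
\begin{itemize}
\item[(1)] If $v'$ extends $v$ to a finite extension $F'$, then $\uA_{v'}(\eta)\leq\uA_v(\eta)+\delta(v'/v)$.
\item[(2)] If $\widetilde v$ is a Gauss extension of $v$, then $\uA_{\widetilde v}(\eta\wedge dy/y)\leq\uA_v(\eta)$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\alpha>\uA_v(\eta)$ be real. We take a universal net of divisorial valuations $u_\lambda\to v$ with $A_{u_\lambda}(\eta)<\alpha$. Any choice among finitely many alternatives is eventually constant along this net.

(1) Let $\varepsilon>0$, and write $\Tr=\Tr_{F'/F}$. By weak approximation there is $h\in F'$ such that $v(\Tr h)-v'(h)<\delta(v'/v)+\varepsilon$, and $v''(h)>v(\Tr h)$ for all other extensions $v''$ of $v$. The trace is the sum of the local traces. So some extension $u'_\lambda$ of $u_\lambda$ satisfies
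\begin{equation}\label{eq-local}
0\leq\delta(u'_\lambda/u_\lambda)\leq u_\lambda(\Tr h)-u'_\lambda(h).
\end{equation}
Let $0\neq g\in F'$ have minimal equation $\sum a_ig^i=0$ over $F$. Eventually $u'_\lambda(g)=u_\lambda(a_i/a_j)/(j-i)$ for fixed $i\neq j$. Hence $u'_\lambda(g)$ converges, and it is eventually zero if its limit is zero. Thus $u'_\lambda$ converges to an extension of $v$. By \eqref{eq-local}, the limit has value at most $v(\Tr h)$ on $h$, so it is $v'$. By Lemma \ref{lem-div} and \eqref{eq-local}, eventually $A_{u'_\lambda}(\eta)<\alpha+\delta(v'/v)+\varepsilon$.

(2) Put $\rho=\widetilde v(y)$. If $m\rho=v(g)$ for some integer $m>0$ and some $g\in F^\times$, put $\rho_\lambda=u_\lambda(g)/m$. Otherwise choose any rational numbers $\rho_\lambda\to\rho$, after refining the net. Let $\widetilde u_\lambda$ be the Gauss extension of $u_\lambda$ with value $\rho_\lambda$. The value of $\widetilde u_\lambda$ on a given nonzero function is eventually $u_\lambda(c)+i\rho_\lambda$ for fixed $c\in F^\times$ and $i\in\mathbb Z$, and it converges to the value of $\widetilde v$. If the limit is zero, then either $i=0=v(c)$, or we are in the first case and $v(c^mg^i)=0$. In both cases the value is eventually zero. Thus $\widetilde u_\lambda\to\widetilde v$, and Lemma \ref{lem-div} applies.
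\end{proof}

The next lemma is the link between Theorems \ref{thm-semi} and \ref{thm-cone}. Its point is that $d$ does not depend on $N$.

\begin{lem}\label{lem-unif}
Let $f:X\to T$ be a projective morphism of $\Lambda$-schemes of finite type, let $H$ be $f$-very ample, and let $t>0$. There is an integer $d$ with the following property. For every $f$-nef $N\in N^1(X/T)_{\mathbb R}$ there is $j>0$ such that, if a curve $C$ in a geometric fiber and a point $z\in C$ satisfy
$$
(H+jN)\cdot C<t\mult_zC,
$$
then $C$ lies in a subvariety of that fiber of $H$-degree at most $d$ on which $N$ is numerically trivial.
\end{lem}

\begin{proof}
Let $S$ be a $T$-scheme of finite type, let $Z\subset X\times_TS$ be closed, and let $\sigma:S\to X$ be a $T$-morphism. We prove the assertion for curves $C\subset Z_s$ and $z=\sigma(s)$, where $s$ runs over the geometric points of $S$. The lemma is the case $S=X$, $Z=X\times_TX$, $\sigma=\mathrm{id}$. The assertion persists when $d$ or $j$ is increased.

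We use induction on the largest dimension of the fibers $Z_s$, and Noetherian induction on $S$. So we may take $S$ integral, shrink it, make a generically finite base change, and treat the components of $Z$ separately. We may therefore assume that $Z\to S$ is flat, that its geometric fibers are integral of dimension $e\geq1$ and degree $d_0$, and that they contain $\sigma(s)$.

Let $U$ be the quotient of $N^1(X/T)_{\mathbb R}$ by the classes that are numerically trivial on all $Z_s$. Let $\mathcal N\subset U$ be the closed cone of classes that are nef on all $Z_s$. It contains $H$ in its interior. The linear form $\mu(N)=N\cdot H^{e-1}\cdot Z_s$ is independent of $s$. It is positive on $\mathcal N\setminus\{0\}$, because every curve in $Z_s$ is a component of a complete intersection of multiples of $H$. Hence $\mathcal N_1=\mathcal N\cap\{\mu=1\}$ is compact. If $\mu(N)=0$, then $Z_s$ is the required subvariety. Otherwise we may rescale so that $N\in\mathcal N_1$.

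Fix $j_0$ with $2^{1-e}j_0>t^ed_0$. By compactness there are finitely many $\mathbb Q$-Cartier classes $B_i$ such that each $N\in\mathcal N_1$ satisfies, for some $i$,
$$
B_i-(\tfrac12H+j_0N)\in\mathcal N\quad\text{and}\quad H+j_0N-B_i\in\mathcal N.
$$
We keep only those $B_i$ that occur in this way. They are ample on the fibers, and $B_i^e\cdot Z_s>t^ed_0\geq t^e\mult_{\sigma(s)}Z_s$. We count dimensions on the generic fiber and shrink $S$. This gives an integer $m>0$ and sections of $mB_i$ on $Z$ that vanish to order at least $mt$ along $\sigma$ and are nonzero on every fiber. Let $Z_i\subset Z$ be their zero loci.

Let $i$ correspond to $N$. If $C\subset Z_s$ does not lie in $Z_i$, then
$$
(H+j_0N)\cdot C\geq B_i\cdot C\geq t\mult_{\sigma(s)}C.
$$
We conclude by applying the induction hypothesis to the finitely many $Z_i$.
\end{proof}

\section{A quick review of stable forms}\label{sec3}

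We use one vanishing theorem. Here $Y^+$ denotes the absolute integral closure of $Y$.

\begin{thm}[{Bhatt, see \cite{Bh} and \cite[Corollary 3.7]{BMP}}]\label{thm-bhatt}
Let $(S,\mathfrak n)$ be an excellent local ring of residue characteristic $p>0$. Let $Y$ be an integral scheme proper over $S$, and let $\mathcal L$ be a big and semiample line bundle on $Y$. Then $H^i(R\Gamma_{\mathfrak n}R\Gamma(Y^+,\mathcal L^{-1}))=0$ for $i<\dim Y$.
\end{thm}

We apply it to $S=V$, and to $S=\cO_{X,z}$ with $Y$ generically finite over $S$. In the second case bigness is automatic. We also use that directed inverse limits of finitely generated modules over a complete Noetherian local ring are exact. This follows from Matlis duality.

\begin{defn}[{Stable forms, compare \cite[Section 4]{BMP}}]\label{def-B}
A {\em system of forms} is a family $\xi=(\xi_{F'})$ of elements $\xi_{F'}\in\omega_{F'}$, compatible under traces, where $F'$ runs over the finite extensions of $F$ in $\overline F$. For a b-divisor $M$ we put
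$$
\bB(M)=\varprojlim_YH^0(Y,\omega_Y(M)).
$$
Here $Y$ runs over the models of all such $F'$ on which $M$ is Cartier, and the maps are traces. We regard $\bB(M)$ as a set of systems of forms.
\end{defn}

These notions do not change when $F$ is replaced by a finite extension. The systems form an $\overline F$-vector space, and $g\bB(M)=\bB(M-\dv g)$. If $M\leq M'$, then $\bB(M)\subset\bB(M')$. If $M$ is defined on a model of $F$, then $\Gal(\overline F/F)$ preserves $\bB(M)$. If moreover $M_X\leq\Sigma$ for a Weil divisor $\Sigma$ on a model $X$ of $F$, then $\xi_F\in H^0(X,\omega_X(\Sigma))$ for all $\xi\in\bB(M)$.

The following lemma is a variant of \cite[Theorem 7.2]{BMP}. From now on, $\varepsilon$ denotes a positive rational number.

\begin{lem}\label{lem-lift}
Let $P$ and $G$ be effective semiample Cartier divisors on a model $X$ of $F$, with $P$ big. Suppose that $\xi\in\bB(P+\varepsilon G)$ for all $\varepsilon$. Then there is a system $\zeta$ for the field $F(t)$ such that $\zeta_{F(t)}=\xi_F\wedge dt/t$ and
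$$
\zeta\in\bB\bigl(P+P_t+\varepsilon(G+P_{1/t})\bigr)\quad\text{for all }\varepsilon.
$$
\end{lem}

\begin{proof}
The divisor $M_\varepsilon=P+P_t+\varepsilon G$ on $X\times\mathbb P^1$ is big and semiample. We extend $\ord_t$ to $\overline{F(t)}$ and identify its residue field with $\overline F$. Consider the pairs $(Y,\varepsilon)$, where $Y\to X\times\mathbb P^1$ is a model of a finite extension of $F(t)$ on which $\varepsilon G$ and $\varepsilon P_{1/t}$ are Cartier. They form a directed set, with $Y$ increasing and $\varepsilon$ decreasing.

The center of the extension of $\ord_t$ on $Y$ is a prime divisor $S_Y$, generically finite over $X\times\{0\}$. By duality, the ideal sheaf sequence of $S_Y$ gives compatible exact sequences
$$
H^0(Y,\omega_Y(S_Y+M_\varepsilon))\to H^0(S_Y,\omega_{S_Y}(M_\varepsilon))\to H^1(Y,\omega_Y^\bullet(M_\varepsilon)).
$$
The inverse limit of the last terms is zero, by Theorem \ref{thm-bhatt} and Matlis duality. On the normalization of $S_Y$, the divisor $M_\varepsilon$ restricts to $P+\varepsilon G$. So $\xi$ defines an element of the limit of the middle terms. We lift it to an element $\zeta$ of the limit of the first terms.

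Since $\varepsilon P_{1/t}$ is Cartier on $Y$, we have $S_Y\leq\varepsilon P_{1/t}$. This gives the required bounds on $\zeta$. On $\mathbb P^1_F$, the form $\zeta_{F(t)}$ has at most simple poles at $0$ and $\infty$ and no other poles, and its residue at $0$ is $\xi_F$. Hence it is $\xi_F\wedge dt/t$, after changing the sign of $\zeta$ if necessary.
\end{proof}

\begin{lem}\label{lem-toric}
Let $t_1,\dots,t_d$ be a transcendence basis of $F/\KK$, where $d\geq0$. There is a system $\xi$ with
$$
\xi_F=\frac1\varpi\,\frac{dt_1}{t_1}\wedge\dots\wedge\frac{dt_d}{t_d}
$$
that lies in $\bB\bigl(\sum P_{t_i}+\varepsilon(P_{1/\varpi}+\sum P_{1/t_i})\bigr)$ for all $\varepsilon$.
\end{lem}

\begin{proof}
First let $F=\KK$. For a finite extension $\KK'$, let $J_{\KK'}$ be the inverse different of $\KK'/\KK$ divided by a uniformizer of $\KK'$. By the trace formula quoted in Lemma \ref{lem-div}, these modules map onto one another under traces. Hence $\varpi^{-1}$ lifts to $\varprojlim J_{\KK'}$, and any lift lies in every $\bB(\varepsilon P_{1/\varpi})$.

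Lemma \ref{lem-lift} now gives such a system $\xi^0$ for $F_0=\KK(t_1,\dots,t_d)$. Put $\xi=\sum\sigma\xi^0$, where $\sigma$ runs over representatives of $\Gal(\overline F/F)\backslash\Gal(\overline F/F_0)$. Computing in a Galois closure of $F/F_0$ gives $\xi_F=\xi^0_{F_0}$.
\end{proof}

In the rest of this section, $X$ is a model of $F$ of dimension $n\geq2$, $z$ is a closed point with local ring $(R,\fm)$, and $0\neq\eta\in\omega_F$. The b-divisor $E$ is defined by $\cO(-E)=\fm\cdot\cO$.

\begin{lem}\label{lem-gen}
Let $M$ be a b-divisor that is semiample over $R$. Suppose that $M-(n+\ell)E$ is big and semiample for an integer $\ell\geq0$. Put $W=\{\xi_F/\eta\mid\xi\in\bB(M)\}$ and $\fa=WR$.
\begin{itemize}
\item[(1)] If $\xi\in\bB(M')$ and $M'\leq M$ over $R$, then $\xi_F/\eta\in\fa$.
\item[(2)] The map $W\to\fa/\fm^{\ell+1}\fa$ is surjective.
\end{itemize}
\end{lem}

\begin{proof}
For a perfect complex $\mathcal P$ on a model over $X$, we take limits over all higher models $\pi:Y\to X$ of finite extensions of $F$:
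$$
\bH^i(\mathcal P)=\varprojlim H^i(Y,\omega_Y^\bullet\otimes^L\mathcal P),\qquad
\bH^i_z(\mathcal P)=\varprojlim\bigl(R^i\pi_*(\omega_Y^\bullet\otimes^L\mathcal P)_z\otimes_R\widehat R\bigr).
$$
Both have long exact sequences. We write $\bB_z(M)=\bH^0_z(\cO(M))$. By Theorem \ref{thm-bhatt} and duality, $\bH^i(\cO(N))=0$ for $i\neq0$ if $N$ is big and semiample. Likewise, $\bH^i_z(\cO(N))=0$ for $i\neq0$ if $N$ is semiample over $R$.

Put $q=n+\ell$. The sheaf $\cO(M)|_{qE}$ is supported over $z$, so $\bH^0$ and $\bH^0_z$ agree on it. Since $\bH^1(\cO(M-qE))=0$, the module $\bB_z(M)$ is the sum of $\bB_z(M-qE)$ and the image of $\bB(M)$.

Let $x_1,\dots,x_n$ generate a reduction of $\fm$. They generate $\cO(-E)$ over $R$ and give an exact Koszul complex
$$
0\to\cO(M-(j-n)E)\to\dots\to\cO(M-(j-1)E)^{\oplus n}\to\cO(M-jE)\to0
$$
over $R$. For $j\geq n$, all the line bundles here are semiample over $R$. So the complex remains exact under $\bH^0_z$, and $\bB_z(M-jE)\subset\fm\bB_z(M-(j-1)E)$. Consequently $\bB_z(M-qE)\subset\fm^{\ell+1}\bB_z(M)$.

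Let $\mathfrak t\subset F\otimes_R\widehat R$ be the image of $\bB_z(M)$ under the trace to $X$ followed by division by $\eta$. It is a finitely generated $\widehat R$-module, and we have shown that $\mathfrak t=W+\fm^{\ell+1}\mathfrak t$. Nakayama's lemma gives $\mathfrak t=\fa\widehat R$, and (2) follows. In (1), $\xi$ defines an element of $\bB_z(M)$. Hence $\xi_F/\eta\in\fa\widehat R\cap F=\fa$ by faithful flatness.
\end{proof}

To iterate Lemma \ref{lem-gen}, we must recover its hypothesis from its conclusion. We will also need to lower the exponent of the base ideal slightly.

\begin{lem}\label{lem-pert}
Let $W\subset F$ be a nonzero finitely generated $V$-module and put $\fa=WR$. Suppose that $W\to\fa/\fm^{\ell+1}\fa$ is surjective for some $\ell\geq1$. Let $B$ be a Cartier divisor and $\Sigma$ a Weil divisor on $X$, with $B\leq\Sigma$ and $(M_W)_X\leq\Sigma$. Then there is a b-divisor $M$ on a model of $F$ such that $M_X\leq\Sigma$, the divisor $M-(\ell-1)E$ is big and semiample, and
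$$
M=(1-\varepsilon)M_W+\varepsilon B\quad\text{over $R$, for some }\varepsilon<1.
$$
\end{lem}

\begin{proof}
By Nakayama's lemma, $W'=W\cap\fm^\ell\fa$ generates $\fm^\ell\fa$. So $M_{W'}=M_W-\ell E$ over $R$. Let $\pi:Y\to X$ be the normalized blow-up of $W\cdot\cO_X$, and let $g:Y\to Y_0$ be the contraction defined by $M_W$.

We claim that no curve $C$ contracted by $g$ meets $\pi^{-1}(z)$. Otherwise $\pi(C)$ is a curve through $z$, since $M_W$ is $\pi$-ample. The bundle $\cO(M_W)|_C$ is trivial, and the sections in $W'$ vanish at a point of $C$. So they vanish on $C$. This is impossible, because $W'$ generates $W\cdot\cO_X$ at the generic point of $\pi(C)$.

Thus $g$ is an isomorphism over a neighborhood of $g(\pi^{-1}(z))$. In particular, $M_W$ is big. Apply Serre's theorem to $g_*\cO_Y(B)$. For large $N$, the module $W''=H^0(Y,(N-1)M_W+B)$ generates this line bundle along $\pi^{-1}(z)$. So $M_{W''}\leq(N-1)M_W+B$, with equality over $R$. The b-divisor
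$$
M=(\ell-1)E+\Bigl(1-\frac1\ell\Bigr)M_{W'}+\frac1{2\ell}M_W+\frac1{2\ell N}M_{W''}
$$
has the required properties, with $\varepsilon=1/(2\ell N)$. Note here that $E_X=0$.
\end{proof}

\section{Proof of theorems}\label{sec4}

We first compare log discrepancies with stable forms.

\begin{defn}\label{def-log}
Let $v$ be a valuation of $F$. Let $\Log(v)$ be the set of systems $\xi$ for which there are finite sets $\Phi\subset\cO_v$ and $\Psi\subset F$ with $\xi\in\bB(P_\Phi+\varepsilon P_\Psi)$ for all $\varepsilon$. We put
$$
w_v(\eta)=\sup\{v(\eta/\xi_F)\mid\xi\in\Log(v),\ \xi_F\neq0\}.
$$
\end{defn}

By \ref{say-b}, we get the same set if we allow $\Psi\subset\overline F$ and let $\Phi$ consist of elements of $\overline F$ integral over $\cO_v$. Hence $\Log(v)$ is stable under multiplication by such integral elements. It is also stable under $\Gal(\overline F/F)$. If $v'$ extends $v$ to a finite extension, then $\Log(v)\subset\Log(v')$, with equality when $v'$ is the only extension.

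\begin{lem}\label{lem-w}
If $v'$ extends $v$ to a finite extension $F'$, then $w_{v'}(\eta)\geq w_v(\eta)+\delta(v'/v)$.
\end{lem}

\begin{proof}
Let $\xi\in\Log(v)$ with $\xi_F=a\eta\neq0$. Let $F''$ be the Galois closure of $F'/F$, let $v''$ extend $v'$ to it, and write $\xi_{F''}=g\eta$. We complete the three fields at $v$, $v'$, and $v''$. Then $a=\sum_\sigma\Tr_{\widehat{F''}/\widehat F}(\sigma g)$, where $\sigma$ runs over coset representatives for the decomposition group of $v''$. After replacing $\xi$ by a conjugate, we may assume that $v(\Tr_{\widehat{F''}/\widehat F}g)\leq v(a)$.

Choose $e\in F''$ very close to $1$ at $v''$ and very close to $0$ at the other extensions of $v$. It is integral over $\cO_v$, so $e\xi\in\Log(v')$. Write $(e\xi)_{F'}=a'\eta$. Then $a'$ is as close as we like to $\Tr_{\widehat{F''}/\widehat{F'}}g$. Hence $v(\Tr_{\widehat{F'}/\widehat F}a')\leq v(a)$, and so $v'(a')\leq v(a)-\delta(v'/v)$.
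\end{proof}

\begin{thm}\label{thm-val}
For every valuation $v$ of a finitely generated extension $F$ of $\KK$, and every $0\neq\eta\in\omega_F$, we have $\uA_v(\eta)\leq w_v(\eta)$.
\end{thm}

\begin{proof}
Both sides increase by $v(g)$ when $\eta$ is multiplied by $g$, so the choice of $\eta$ is irrelevant. For $F=\KK$ we have $\uA_v(1)=1\leq w_v(1)$ by Lemma \ref{lem-toric}. By Lemmas \ref{lem-A} and \ref{lem-w}, the inequality passes to finite extensions. So we may assume it for a valuation $v_0$ of $F$, and we must prove it for an extension $v$ of $v_0$ to $F(t)$. We extend $v$ to $\overline F(t)$.

\setcounter{step}{0}
\begin{step}
In this step we approximate $v$. Fix finitely many nonzero polynomials in $F[t]$, including $t$. Let $\rho$ be the maximum of $v(t-b)$ over their roots $b$, and consider the disc
$$
\mathbb D=\{b\in\overline F\mid v(t-b)\geq\rho\}.
$$
Choose $a\in\mathbb D$ of the smallest possible degree $m$ over $F$, and let $Q$ be its minimal polynomial. Let $u$ be the Gauss extension of $v|_{\overline F}$ in the variable $t-a$ with value $\rho$. For $b\in\overline F$,
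$$
u(t-b)=\min\{\rho,v(a-b)\}=\min\{\rho,v(t-b)\}.
$$
From now on we restrict $u$ to $F(t)$. We have $u\leq v$ on $F[t]$, with equality on the given polynomials. So $u$ can be made to lie in any neighborhood of $v$. By lower semicontinuity, it suffices to prove
\begin{equation}\label{eq-goal}
\uA_u(\eta\wedge dt)\leq w_v(\eta\wedge dt).
\end{equation}

A nonzero $g\in F[t]$ of degree less than $m$ has no root in $\mathbb D$. Therefore
\begin{equation}\label{eq-small}
u(g)=v(g)=v(g(a))\qquad(\deg g<m).
\end{equation}
Moreover, $Q$ is irreducible over $\widehat F$. Otherwise we could approximate the minimal polynomial of $a$ over $\widehat F$ by a polynomial over $F$ of the same degree. By continuity of roots, the latter would have a root in $\mathbb D$, contrary to the choice of $m$. Thus $v_a=v|_{F(a)}$ is the only extension of $v_0$ to $F(a)$.
\end{step}

\begin{step}
In this step we prove
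\begin{equation}\label{eq-upper}
\uA_u(\eta\wedge dt)\leq u(Q)-v(Q'(a))+\uA_{v_0}(\eta)+\delta(v_a/v_0).
\end{equation}
Let $h=g+Qh_1$ in $F[t]$, with $\deg g<m$. Then $u(h)\leq v(h(a))=u(g)$, so $u(h)=\min\{u(g),u(Qh_1)\}$. By induction,
$$
u\Bigl(\sum g_iQ^i\Bigr)=\min_i\bigl(v(g_i(a))+i\,u(Q)\bigr)\qquad(\deg g_i<m).
$$
In particular, $u_0=u|_{F(Q)}$ is a Gauss extension of $v_0$.

The elements $1,a,\dots,a^{m-1}$ are linearly independent over $\widehat F$. So there is a constant $\gamma$ such that each coefficient of each $g$ of degree less than $m$ has value at least $v(g(a))-\gamma$. For $h=\sum_{j<m}h_j(Q)t^j$, the last display then gives $u_0(h_j)\geq u(h)-\gamma$. Hence $1,t,\dots,t^{m-1}$ stay independent over the completion of $F(Q)$. The local degree of $u$ over $u_0$ is therefore $m$, and the local trace is $\Tr_{F(t)/F(Q)}$.

For $\deg g<m$, Euler's formula shows that
$$
\Tr_{F(t)/F(Q)}\frac{g(t)}{Q'(t)}=\Tr_{F(a)/F}\frac{g(a)}{Q'(a)},
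$$
both sides being the coefficient of $t^{m-1}$ in $g$. By \eqref{eq-small}, the two elements whose traces we take have the same value. As $F(a)$ is dense in its completion, $\delta(u/u_0)\leq\delta(v_a/v_0)$. Since $\eta\wedge dt=(Q/Q')\,\eta\wedge dQ/Q$, the two parts of Lemma \ref{lem-A} give \eqref{eq-upper}.
\end{step}

\begin{step}
Let $\xi\in\Log(v_a)$ with $\xi_{F(a)}=c\eta\neq0$. We may assume that the corresponding set $\Phi\subset\cO_{v_a}$ contains a transcendence basis. Its elements are integral over $\cO_{v_0}$, and hence over $\cO_v$. Choose $N$ such that $\varpi^N(t-a)$ is integral over $\cO_v$. We apply Lemma \ref{lem-lift} to the field $F(a)$ and this variable. We obtain $\zeta\in\Log(v)$ with $\zeta_{F(a,t)}=c\eta\wedge dt/(t-a)$. Taking the trace gives
$$
\zeta_{F(t)}=\frac{g(t)}{Q(t)}\,\eta\wedge dt,\qquad\deg g<m,\quad g(a)=cQ'(a).
$$
By \eqref{eq-small}, $w_v(\eta\wedge dt)\geq v(Q)-v(Q'(a))-v(c)$. We take the supremum over $\xi$, and use $v(Q)\geq u(Q)$ and Lemma \ref{lem-w}. This yields
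$$
w_v(\eta\wedge dt)\geq u(Q)-v(Q'(a))+w_{v_0}(\eta)+\delta(v_a/v_0).
$$
Together with \eqref{eq-upper} and the inequality for $v_0$, this proves \eqref{eq-goal}.\qedhere
\end{step}
\end{proof}

We can now prove the basic semipositivity theorem.

\begin{proof}[Proof of Theorem \ref{thm-basic}]
Suppose that $D\cdot C<0$. Step \ref{s1} measures functions against the base ideals of $D$. Step \ref{s2} proves an inequality for this measure by adding $K_X$ repeatedly. Step \ref{s3} transfers the inequality to a single valuation, and Step \ref{s4} obtains a contradiction.

Let $F$ be the function field of $X$ and put $(R,\fm)=\cO_{X,z}$. We take $K_X=\dv\eta$ with $0\neq\eta\in\omega_{X,z}$. There is an effective Cartier divisor $\Theta$, not passing through $z$, with $K_X+\Theta\geq0$. We move $L$ in its $\mathbb Q$-linear equivalence class so that its support misses $z$.

Fix $m_0>0$ such that $m_0D$ and $m_0L$ are Cartier and (iii) holds for $m_0D$. Let $\theta\in R$ be a local equation of $m_0(K_X+\Delta)$. It is also a local equation of $m_0D$. By (ii), we can fix a multiple $r\geq2m_0$ of $m_0$ such that $D+r(L-(n+1)E)$ is ample on the blow-up of $z$.

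\setcounter{step}{0}
\begin{step}\label{s1}
For a positive multiple $m$ of $m_0$, let $mZ_m$ be the effective b-divisor defined by the base ideal of $|mD|$. Then $D-Z_m$ is semiample and $Z_{mj}\leq Z_m$. For $0\neq h\in R$ we put
$$
\nu(h)=\sup\{k\in\mathbb Q_{\geq0}\mid\dv h\geq kZ_m\text{ over $R$ for some $m$}\},
$$
and we put $\nu(0)=\infty$. Then
\begin{equation}\label{eq-pseudo}
\nu(g+h)\geq\min\{\nu(g),\nu(h)\},\quad\nu(gh)\geq\nu(g)+\nu(h),\quad\nu(h^j)=j\nu(h).
\end{equation}
We have $\nu\geq m$ on the base ideal of $|mD|$ at $z$. In particular, $\nu(\varpi)>0$.

We claim that $\nu(1)=0$ and that $\nu$ is finite on $R\setminus\{0\}$. By \cite{dJ}, there is a regular projective alteration $Y$ of the blow-up of $C$. Let $\Gamma$ be a prime divisor on $Y$ that maps onto $C$. Put $\gamma=H^{n-2}\cdot\Gamma$, where $H$ is ample on $Y$. Then $D\cdot\gamma<0$. For every $\Sigma\in|mD|$ we have
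$$
\bigl(mD-(\ord_\Gamma\Sigma)\Gamma\bigr)\cdot\gamma\geq0.
$$
Hence $\Gamma\cdot\gamma<0$, and $\ord_\Gamma Z_m\geq\kappa:=(D\cdot\gamma)/(\Gamma\cdot\gamma)>0$ for all $m$. So $\nu\leq\kappa^{-1}\ord_\Gamma$, which proves the claim.
\end{step}

\begin{step}\label{s2}
Let $\Phi\subset F^\times$ be a finite set containing $1$, and put $P=P_\Phi$. We write $\Phi^j$ for the set of products of $j$ elements of $\Phi$. Let $G$ be an effective b-divisor. Let $\xi$ be a system that lies in $\bB(P+\varepsilon G)$ for all $\varepsilon$, with $\xi_F=a\eta\neq0$. Finally, let $0\neq c\in R$ satisfy
\begin{equation}\label{eq-c}
\begin{gathered}
\dv(ca^i)\geq rP+G\ \text{ over $R$}\quad(0\leq i<r),\\
ca^r\in R,\qquad\nu(cg)>m_0\quad(g\in\Phi^r).
\end{gathered}
\end{equation}
Every sufficiently divisible $c$ will do. We call $(\Phi,G,\xi,c)$ a {\em test datum}, and we put $b=ca^r\theta^{r/m_0}\in R$. In this step we prove
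\begin{equation}\label{eq-main}
\nu(hb)\geq\min_{g\in\Phi^r}\nu(hcg)+\frac r2\qquad\text{for all }h\in R.
\end{equation}

We may assume that $h\neq0$. Let $k$ be the largest multiple of $m_0$ that is strictly less than $\min_g\nu(hcg)$. Then $k>0$, and there is $m$ with
$$
\dv(hc)\geq kZ_m+rP\quad\text{over }R.
$$
Put $B=kD+rL$ and $s=hc\,\theta^{-k/m_0}$. Then $B$ is Cartier, and $B+\dv s=\dv(hc)$ over $R$. For $0\leq i<r$ we construct b-divisors $M_i$ on models of $F$ with the following properties.
\begin{itemize}
\item[(a)] $(M_i)_X\leq B+iK_X$.
\item[(b)] $M_i$ is semiample over $R$, and $M_i-(r-i)(n+1)E$ is big and semiample.
\item[(c)] $M_i+\dv(sa^i)\geq(r-i)P+\varepsilon_iG$ over $R$, for some rational $\varepsilon_i>0$.
\end{itemize}

We start with
$$
M_0=B-(k-1)Z_m=(k-1)(D-Z_m)+D+rL.
$$
Property (a) is clear, and (b) holds by the choice of $r$. Property (c) holds because, over $R$,
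$$
M_0+\dv s=\Bigl(1-\frac1k\Bigr)\bigl(\dv(hc)-kZ_m\bigr)+\frac1k\dv(hc)\geq rP+\frac1kG.
$$

Suppose that $M_i$ is given. We apply Lemma \ref{lem-gen} to it, with $\ell=(r-i-1)(n+1)+1$. By (a), the resulting module $W$ lies in $H^0(X,B+(i+1)K_X)$. Let $g\in\Phi^{r-i-1}$. The system $sa^ig\,\xi$ lies in $\bB(P+\varepsilon_iG-\dv(sa^ig))$. By (c), this b-divisor is at most $M_i$ over $R$. So Lemma \ref{lem-gen} (1) gives
\begin{equation}\label{eq-in}
sa^{i+1}g\in WR\qquad(g\in\Phi^{r-i-1}).
\end{equation}

Now assume that $i+1<r$, and put $B'=B-(i+1)\Theta$. By \eqref{eq-in} and \eqref{eq-c}, we have
$$
M_W+\dv(sa^{i+1})\geq(r-i-1)P,\qquad B'+\dv(sa^{i+1})\geq rP+G
$$
over $R$. By Lemma \ref{lem-gen} (2), we can apply Lemma \ref{lem-pert} to $W$, $B'$, and $\Sigma=B+(i+1)K_X$. Let $M_{i+1}$ be the resulting b-divisor. It satisfies (a) and (b). Over $R$ it equals $(1-\varepsilon)M_W+\varepsilon B'$, so it satisfies (c) as well.

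Finally, take $i=r-1$ in \eqref{eq-in}. Since $\Delta\geq0$, we have $B+rK_X\leq(k+r)D$. So $sa^r$ is an $R$-linear combination of global sections of $(k+r)D$. In other words, $hb=sa^r\theta^{(k+r)/m_0}$ lies in the base ideal of $|(k+r)D|$ at $z$. Thus
$$
\nu(hb)\geq k+r\geq\min_g\nu(hcg)-m_0+r,
$$
which gives \eqref{eq-main}.
\end{step}

\begin{step}\label{s3}
In this step we make $\nu$ additive, by the argument of \cite[Theorem 1.2.1]{Be}. Fix a nonzero $c_0\in\varpi\theta R$ such that $\Spec R[1/c_0]$ lies in the smooth locus of the generic fiber of $X$.

Let $x:R\to[0,\infty]$ satisfy $x(1)=0$, the relations \eqref{eq-pseudo}, and the inequalities \eqref{eq-main} for all test data, with $x$ in place of $\nu$. If $x(e)<\infty$, we put
$$
x_e(h)=\lim_{j\to\infty}\bigl(x(e^jh)-jx(e)\bigr).
$$
The sequence is non-decreasing, so $x_e\geq x$. Passing to the limit shows that $x_e$ has all the properties just listed. In addition, $x_e(eh)=x(e)+x_e(h)$.

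Consider the set of all such functions $x\geq\nu$ that also satisfy $x(c_0h)=\nu(c_0)+x(h)$ for all $h$. It contains $\nu_{c_0}$ and is stable under $x\mapsto x_e$. It is also stable under suprema of chains, because the minimum in \eqref{eq-main} is over a finite set. Let $x$ be a maximal element. Then $x_e=x$ whenever $x(e)<\infty$. Hence $x(eh)=x(e)+x(h)$ for all $e,h\in R$. In particular, $\fp=\{x=\infty\}$ is a prime ideal. We have $c_0\notin\fp$ and $0<x(\varpi)<\infty$, and every test datum satisfies
\begin{equation}\label{eq-x}
x(b)\geq\min_{g\in\Phi^r}x(cg)+\frac r2.
\end{equation}
\end{step}

\begin{step}\label{s4}
First suppose that $\fp\neq0$. The generic fiber of $X$ is smooth at $\fp$. The form $\eta$ generates $\omega_X$ at $\fp$, because $\theta\notin\fp$ and both $K_X$ and $\Delta$ are effective near $z$. In characteristic zero, the cotangent space of $R_\fp$ injects into the fiber of $\Omega^1_{X/V}$ at $\fp$. So there are $t_1,\dots,t_{n-1}\in R$, with $t_1\in\fp$, whose differentials form a basis at $\fp$. After adding $1$ where necessary, we have $t_i\notin\fp$ for $i\geq2$.

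Take $\xi$ from Lemma \ref{lem-toric}. Then we can choose $\Phi\subset R$, and $G=\dv(\varpi t_1\cdots t_{n-1})$ over $R$. Moreover, $at_1$ is a unit of $R_\fp$. Hence \eqref{eq-c} holds for $c=t_1^rc'$, where $c'\in R\setminus\fp$ is sufficiently divisible. For this test datum, $b\notin\fp$, while $cg\in\fp$ for all $g\in\Phi^r$. This contradicts \eqref{eq-x}.

Therefore $\fp=0$, and $v=x/x(\varpi)$ is a valuation of $F$ with center in $\Spec R$. Let $\xi\in\Log(v)$ with $\xi_F=a\eta\neq0$. It is part of a test datum with $\Phi\subset\cO_v$. The minimum in \eqref{eq-x} is then $x(c)$, and we get $x(a)+x(\theta)/m_0\geq1/2$. Since $\xi$ was arbitrary,
$$
w_v(\eta)\leq\frac{v(\theta)}{m_0}-\frac1{2x(\varpi)}.
$$
On the other hand, (i) gives $A_u(\eta)\geq u(\theta)/m_0$ for every divisorial $u$ in a neighborhood of $v$. Hence $\uA_v(\eta)\geq v(\theta)/m_0$. This contradicts Theorem \ref{thm-val}.\qedhere
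\end{step}
\end{proof}

Theorem \ref{thm-semi} follows by compactification. In characteristic zero we use \cite[Theorem 1.1]{F1}: the cone theorem holds for a log canonical pair $(Y,\Delta_Y)$ projective over a variety, and each negative extremal ray contains a curve $C$ with $-(K_Y+\Delta_Y)\cdot C\leq2\dim Y$. By the Lefschetz principle, it applies over any algebraically closed field of characteristic zero.

\begin{proof}[Proof of Theorem \ref{thm-semi}]
If $C'\to C$ is a finite morphism of curves of degree $e$ that maps $z'$ to $z$, then $\mult_{z'}C'\leq e\mult_zC$. So the hypothesis passes to the normalization of $X$, where ampleness can be checked. We may thus assume that $X$ is normal and integral, that $n\geq2$, and that $T$ is affine.

Choose $\lambda<1$ with $2n\lambda>\max\{n+1,2n-2\}$. Choose a $\mathbb Q$-Cartier divisor $L'$ such that $L'-\lambda L$ and $L-L'$ are $f$-ample. It suffices to show that $D=K_X+\Delta+L'$ is $f$-nef.

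On the geometric generic fiber of $X$ over $\Lambda$, the divisor $K_X+\Delta+(1-1/n)L$ is $f$-nef by \cite[Theorem 1.1]{F1}. So $D$ is $f$-ample on the generic fiber. It remains to consider a curve $C$ in the geometric fiber over a closed point of $T$ that lies over a maximal ideal of $\Lambda$. Let $V$ be the completed strict henselization of $\Lambda$ at that ideal. Its residue field is algebraically closed.

The map $\Lambda\to V$ is regular, so $X_V$ is normal. By Zariski's lemma, a divisor over $X_V$ with center in the special fiber appears after repeatedly blowing up its centers (see \cite[Lemma 2.45]{KM}). It therefore appears on the normalized blow-up of an ideal containing a power of $\varpi$. Such an ideal is defined over an \'etale $\Lambda$-algebra. Normalization and discrepancies commute with regular base change, so the divisor has non-negative log discrepancy.

We replace $T$ by $T_V$, and $X$ by the component of $X_V$ that contains $C$. Choose a closed point $z\in C$. By hypothesis, $L'-2n\lambda E$ is nef over $T$ on the blow-up of $z$. Also, $L'-\varepsilon E$ is ample over $T$ for small $\varepsilon$. Hence $L'-(n+1)E$ is ample over $T$.

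Embed $T$ as a closed subscheme of $\mathbb A^N_V$. We take a normal projective compactification $\overline X\to\mathbb P^N_V$ of $X\to\mathbb A_V^N$ on which $L'$ extends to a relatively ample $\mathbb Q$-divisor $\overline L$. After a normalized blow-up outside $X$ and a small change of $\overline L$ outside $X$, the divisor $D$ also extends to a $\mathbb Q$-Cartier divisor $\overline D$. Let $H_\infty$ be the pull-back of the hyperplane at infinity. Its support is $\overline X\setminus X$.

We first add a large multiple of $H_\infty$ to $\overline L$, so that $\overline L$ and $\overline L-(n+1)E$ become ample. We then add a large multiple of $H_\infty$ to $\overline D$. This makes $\overline\Delta=\overline D-K_{\overline X}-\overline L$ effective. It also lets us extend to $\overline X$ finitely many sections of a multiple of $D$ that generate it on $X_\KK$. Now Theorem \ref{thm-basic} applies to $(\overline X,\overline\Delta)$, $\overline L$, and $z$. Hence $D\cdot C\geq0$.
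\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-cone}]
Let $H$ be $f$-very ample and fix $\varepsilon>0$. Let $d$ be given by Lemma \ref{lem-unif} for $t=2n/\varepsilon$. The classes of curves of $H$-degree at most $d$ are lattice points in a compact set, so they are finite in number. Let $\mathcal C$ be the cone generated by them and by $\NE(X/T)_{K_X+\Delta+\varepsilon H\geq0}$. It is closed. We claim that $\mathcal C=\NE(X/T)$.

Otherwise there is a class that is positive on $\mathcal C\setminus\{0\}$ and is not $f$-nef. Adding a multiple of $H$, we get an $f$-nef class $N$ that is positive on $\mathcal C\setminus\{0\}$ and vanishes on some nonzero $\gamma\in\NE(X/T)$. A subvariety of positive dimension and degree at most $d$ contains a curve of degree at most $d$. So $N$ is not numerically trivial on any such subvariety. By Lemma \ref{lem-unif}, Theorem \ref{thm-semi} applies to $L=\varepsilon(H+jN)$ for some $j$. Thus $(K_X+\Delta+\varepsilon H)\cdot\gamma>0$. Then $\gamma\in\mathcal C$, a contradiction.

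By the claim, there are only finitely many $(K_X+\Delta+\varepsilon H)$-negative extremal rays for each $\varepsilon$. The cone $\NE(X/T)$ is the convex hull of its extremal rays. It therefore remains to find a curve satisfying (3) in each $(K_X+\Delta)$-negative extremal ray $\mathcal R$.

By the claim for small $\varepsilon$, the cone $\NE(X/T)$ is the sum of $\mathcal R$ and a closed convex cone that meets $\mathcal R$ only at $0$. Hence there is an $f$-nef class $N$ whose zero set in $\NE(X/T)$ is exactly $\mathcal R$. Choose $\lambda>0$ with $(K_X+\Delta+\lambda H)\cdot\mathcal R=0$. Take $j$ from Lemma \ref{lem-unif} for $N$ and $t=2n/\lambda$. The class $K_X+\Delta+\lambda(H+jN)$ vanishes on $\mathcal R$, so it is not $f$-ample. By Theorem \ref{thm-semi}, there are $C$ and $z$ with
$$
\lambda(H+jN)\cdot C<2n\mult_zC.
$$
By the choice of $j$, we have $N\cdot C=0$. Thus $C$ spans $\mathcal R$, and
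$$
0<-(K_X+\Delta)\cdot C=\lambda H\cdot C<2n\mult_zC.\qedhere
$$
\end{proof}

\section{Proof of corollaries}\label{sec5}

Corollaries \ref{cor-rat} and \ref{cor-strict} follow from Theorem \ref{thm-cone} in the usual way.

\begin{proof}[Proof of Corollary \ref{cor-rat}]
Let $\tau$ be the supremum, so that $0<\tau<\infty$. The class $H+\tau(K_X+\Delta)$ is $f$-nef but not $f$-ample, so it vanishes on an extremal ray. This ray is $(K_X+\Delta)$-negative, and hence is spanned by a curve $C$. Therefore $\tau=-(H\cdot C)/((K_X+\Delta)\cdot C)$ is rational.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-strict}]
If $N$ is not $f$-ample, then it vanishes on an extremal ray. This ray is $(K_X+\Delta)$-negative, because $N-(K_X+\Delta)$ is $f$-ample. So it contains a curve, contrary to the hypothesis. The second assertion follows from Theorem \ref{thm-cone} with $A=-\frac12(K_X+\Delta)$.
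\end{proof}

For the last corollary we use Theorem \ref{thm-semi} directly.

\begin{proof}[Proof of Corollary \ref{cor-fib}]
Let $H$ be $f$-very ample and let $\varepsilon>0$. It suffices to show that $K_X+\Delta+\varepsilon H+2n\,g^*H_Y$ is $f$-nef. Suppose that it is not. Since $K_X+\Delta+\varepsilon H$ is $g$-ample, there is a smallest $\mu>2n$ such that
$$
N=K_X+\Delta+\varepsilon H+\mu\,g^*H_Y
$$
is $f$-nef. Choose $j>0$ such that $jN-2nH$ is $g$-ample, and put $L=\varepsilon H+2n\,g^*H_Y+jN$. This divisor is $f$-ample.

If $g$ contracts $C$, then $L\cdot C\geq2nH\cdot C\geq2n\mult_zC$. Otherwise $L\cdot C\geq2n\,g^*H_Y\cdot C\geq2n\mult_zC$. By Theorem \ref{thm-semi}, the divisor
$$
K_X+\Delta+L=(j+1)N-(\mu-2n)g^*H_Y
$$
is $f$-ample. This contradicts the minimality of $\mu$.
\end{proof}

\begin{thebibliography}{BMP}

\bibitem[A]{A} F.~Ambro, Quasi-log varieties, Proc. Steklov Inst. Math. \textbf{240} (2003).

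\bibitem[Be]{Be} V.~G.~Berkovich, {\em Spectral theory and analytic geometry over non-Archimedean fields}, Amer. Math. Soc., 1990.

\bibitem[Bh]{Bh} B.~Bhatt, Cohen--Macaulayness of absolute integral closures, arXiv:2008.08070.

\bibitem[BMP]{BMP} B.~Bhatt, L.~Ma, Zs.~Patakfalvi, K.~Schwede, K.~Tucker, J.~Waldron, J.~Witaszek, Globally $+$-regular varieties and the minimal model program for threefolds in mixed characteristic, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{138} (2023).

\bibitem[Ca]{Ca} E.~Canton, Berkovich log discrepancies in positive characteristic, arXiv:1711.03002.

\bibitem[CTX]{CTX} P.~Cascini, H.~Tanaka, C.~Xu, On base point freeness in positive characteristic, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{48} (2015).

\bibitem[dJ]{dJ} A.~J.~de Jong, Smoothness, semi-stability and alterations, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{83} (1996).

\bibitem[De]{De} J.-P.~Demailly, Singular Hermitian metrics on positive line bundles, Lecture Notes in Math. \textbf{1507}, Springer, 1992.

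\bibitem[F1]{F1} O.~Fujino, Fundamental theorems for the log minimal model program, Publ. Res. Inst. Math. Sci. \textbf{47} (2011).

\bibitem[F2]{F2} O.~Fujino, Semipositivity theorems for moduli problems, Ann. of Math. \textbf{187} (2018).

\bibitem[HLS]{HLS} C.~Hacon, A.~Lamarche, K.~Schwede, Global generation of test ideals in mixed characteristic and applications, arXiv:2106.14329.

\bibitem[JM]{JM} M.~Jonsson, M.~Musta\c t\u a, Valuations and asymptotic invariants for sequences of ideals, Ann. Inst. Fourier \textbf{62} (2012).

\bibitem[Ke]{Ke} D.~S.~Keeler, Ample filters of invertible sheaves, J. Algebra \textbf{259} (2003).

\bibitem[Kl]{Kl} S.~L.~Kleiman, Toward a numerical theory of ampleness, Ann. of Math. \textbf{84} (1966).

\bibitem[Ko]{Ko} J.~Koll\'ar, Projectivity of complete moduli, J. Differential Geom. \textbf{32} (1990).

\bibitem[KM]{KM} J.~Koll\'ar, S.~Mori, {\em Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.

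\bibitem[Mac]{Mac} S.~MacLane, A construction for absolute values in polynomial rings, Trans. Amer. Math. Soc. \textbf{40} (1936).

\bibitem[Mae]{Mae} M.~Maex, The integral (log) cotangent complex of extensions of valued fields, arXiv:2604.01992.

\bibitem[Mo]{Mo} S.~Mori, Threefolds whose canonical bundles are not numerically effective, Ann. of Math. \textbf{116} (1982).

\bibitem[PS]{PS} M.~Popa, C.~Schnell, On direct images of pluricanonical bundles, Algebra Number Theory \textbf{8} (2014).

\bibitem[Se]{Se} J.-P.~Serre, {\em Local fields}, Springer, 1979.

\bibitem[Si]{Si} Y.-T.~Siu, Invariance of plurigenera, Invent. Math. \textbf{134} (1998).

\bibitem[TY]{TY} T.~Takamatsu, S.~Yoshikawa, Minimal model program for semi-stable threefolds in mixed characteristic, J. Algebraic Geom. \textbf{32} (2023).

\bibitem[Ta]{Ta} H.~Tanaka, Minimal model program for excellent surfaces, Ann. Inst. Fourier \textbf{68} (2018).

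\bibitem[Te]{Te} M.~Temkin, Metrization of differential pluriforms on Berkovich analytic spaces, in {\em Nonarchimedean and tropical geometry}, Springer, 2016.

\bibitem[W]{W} J.~Waldron, The cone theorem for effective fourfold pairs in characteristic $p>5$, arXiv:2608.14236.

\end{thebibliography}

\end{document}
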